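\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linktocpage=true]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calH}{\mathcal H}
\newcommand{\calU}{\mathcal U}
\newcommand{\Kq}{\widetilde K}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
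\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}

\title[Rational equivalence on cubic hypersurfaces]{A local-global principle for rational equivalence on cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that rational equivalence of zero-cycles satisfies the local-global principle on every smooth cubic hypersurface of dimension at least three with a rational point over a number field. In dimension at least five, we compute the Chow group of zero-cycles, and we show that two rational points are $R$-equivalent if and only if they lie on the same real components.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Chords and tangents produce a wealth of relations between the points of a cubic hypersurface, and it has been a problem since Manin's book \cite{MAN} to determine how many essentially different points remain. There are two standard ways to make this precise for a smooth projective variety $X$ over a field $k$. One is \emph{$R$-equivalence}, which identifies rational points joined by a chain of images of $\PP^1_k$. The other is rational equivalence, measured by the subgroup $A_0(X)\subset\CH_0(X)$ of classes of degree zero.

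A good deal is known over $p$-adic fields. On a rationally connected variety, the $R$-equivalence classes are open and finite in number by work of Koll\'ar \cite{KOL99}. For smooth cubic hypersurfaces of dimension at least $10$, Madore \cite{MAD} proved that both relations are trivial; see \cite[\S12.6]{CT11} and \cite{EW} for discussions of smaller dimensions. Over number fields, one would like to reduce to such local questions. For geometrically rational surfaces, work of Bloch \cite{BLO}, Colliot-Th\'el\`ene and Sansuc \cite{CTS81} and Colliot-Th\'el\`ene \cite{CT83} embeds the group of everywhere locally trivial classes in the Tate--Shafarevich group of a torus. In higher dimension, there are results for intersections of two quadrics \cite{CTSSD} and for quadric fibrations \cite{PS}, which rest on the theory of quadratic forms. The general local-global conjecture for zero-cycles \cite{CT95} describes the image of $\CH_0(X)$ in the local Chow groups and says nothing about the kernel.

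In this paper, we show that this kernel vanishes for all smooth cubic hypersurfaces of dimension at least three with a rational point. We then use this to determine both equivalence relations in dimension at least five.

\subsection{Results}
Let $X\subset\PP^{n+1}$ be a smooth cubic hypersurface of dimension $n$ over a number field $k$. By a theorem of Koll\'ar and Szab\'o \cite{KS}, we have $A_0(X_v)=0$ for almost all places $v$. Hence there is a homomorphism
\begin{equation}\label{eqn:loc}
A_0(X)\longrightarrow\bigoplus_v A_0(X_v).
\end{equation}

\begin{question}
Is \eqref{eqn:loc} injective when $n\geq3$?
\end{question}

Our main result gives a positive answer whenever $X$ has a rational point. There is no assumption on the reduction of $X$ or on the lines which it contains.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq3$ over a number field $k$, with $X(k)\neq\emptyset$. Then \eqref{eqn:loc} is injective.
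\end{theorem}

For $n\geq5$, the $p$-adic terms in \eqref{eqn:loc} vanish (Proposition \ref{prop:local}), and only the real places remain. The real locus of a smooth cubic hypersurface has one or two connected components.

\begin{theorem}\label{thm:five}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq5$ over a number field $k$, with $X(k)\neq\emptyset$. Let $r$ be the number of real places $v$ for which $X(k_v)$ is disconnected.
\begin{enumerate}
\item The map \eqref{eqn:loc} is an isomorphism, and $A_0(X)\cong(\Z/2\Z)^r$.
\item Two points of $X(k)$ are $R$-equivalent if and only if they lie on the same connected component of $X(k_v)$ for every real place $v$.
\end{enumerate}
\end{theorem}

Browning and Vishe \cite{BV} proved that $X(k)\neq\emptyset$ when $n\geq8$, so the following is a special case.

\begin{corollary}
Let $X$ be a smooth cubic hypersurface of dimension $n$ over a totally imaginary number field $k$. If $n\geq8$, or if $n\geq5$ and $X(k)\neq\emptyset$, then $\CH_0(X)=\Z$ and $X(k)$ is a single $R$-equivalence class.
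\end{corollary}

\begin{note}
We do not determine the image of \eqref{eqn:loc} for $n=3,4$. Theorem \ref{thm:five}(ii) bounds the number of $R$-equivalence classes by $2^r$, but we do not claim that every choice of real components contains a rational point.
\end{note}

The proof of Theorem \ref{thm:main} has two steps. In Section \ref{sec:sep}, we show that the class of a rational point depends only on its approximate position at a fixed finite set of places. To do so, we pass a cubic surface through two given points, and we control that surface at all remaining primes by avoiding a subset of codimension two in the space of linear sections. In Section \ref{sec:lgp}, we realise each local equivalence over a finite extension of $k$ and descend it by a trace. The trace is constructed in Section \ref{sec:trace} from rational curves tangent to $X$ along a closed point.

Residual intersections of this general kind go back to Coray \cite{COR}; see \cite{AS} for recent progress. Our use of chords to study the closure of a set of rational points follows Manin \cite{MAN} and Swinnerton-Dyer \cite{SD}.

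\subsection{Conventions}
\subsubsection*{Number theory}
For a place $v$ of a number field $k$, we write $k_v$ for the completion, $\calO_v$ for its ring of integers when $v$ is finite, and $X_v=X\times_k k_v$. Given a finite set of places $S$ and a finite extension $M/k$, we write $X(M_S)$ for the product of the spaces $X(M_w)$ over the places $w$ above $S$. A $p$-adic field is a finite extension of $\Q_p$. We denote Weil restriction by $\Res$ and push-forward along a finite field extension by $\Tr$.

\subsubsection*{Geometry}
Apart from residue fields, all fields have characteristic zero. Throughout, $X\subset\PP^{n+1}$ is a smooth cubic hypersurface with $n\geq2$, defined by a form $F$ with associated symmetric trilinear form $F(\cdot,\cdot,\cdot)$. We write $h\in\CH_0(X)$ for the class of a line section. A line is \emph{transverse} if it meets $X$ in three distinct geometric points. The third point of $X$ on the line $PQ$ is denoted by $P\circ Q$.

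On the tangent hyperplane $T_P$, in coordinates $(x,e)$ with $P=(1,0)$, we have $F=xq_P(e)+c_P(e)$. Here $q_P$ is a quadratic form and $c_P$ is a cubic form, both in $n$ variables.

If $E$ is a smooth plane section with a rational point $O$, then we give $E$ the group law with origin $O$ and set $\theta=O\circ O$, so that $x\circ y=\theta-x-y$. Thus $2P$ is a point of $E$, while $2[P]$ is a cycle.

We write $z\equiv z'$ if two cycles have the same image in $\CH_0(X)\otimes\Z[1/2]$, and we abbreviate $[P]\equiv[Q]$ to $P\equiv Q$. This relation is unchanged by quadratic extensions of the ground field.

\section{Chords, tangents and traces}\label{sec:trace}
In this section we work over an arbitrary field $K$. We construct a map which turns zero-cycles into points, and we use it to compare our two equivalence relations.

\subsection{Chords and tangents}
We begin with some well-known facts.

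\begin{lemma}\label{lem:basic}
Let $P\in X(K)$.
\begin{enumerate}
\item We have $3[P]\equiv h$, with equality in $\CH_0(X)$ if $q_P$ is isotropic. The group $A_0(X)$ is killed by $6$.
\item If $Q\in X(K)$ lies in $T_P$, then $Q\equiv P$.
\item If $X$ contains a line, then $A_0(X)$ is killed by $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A zero of $q_P$ gives a line through $P$ which lies in $X$ or has triple contact at $P$, whence $3[P]=h$. Such a zero exists over an extension of degree at most $2$. As $A_0(X)$ is generated by the classes $\Tr_{L/K}([Q]-[P])$ with $Q\in X(L)$, we obtain (i). In (ii), if $Q\neq P$, then the line $PQ$ gives $2[P]+[Q]=h$. For (iii), note that every tangent hyperplane meets the line, and apply (i) and (ii) over all finite extensions.
\end{proof}

The next lemma is a form of the birational invariance of $R$-equivalence due to Colliot-Th\'el\`ene and Sansuc \cite{CTS77}.

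\begin{lemma}\label{lem:spec}
Each rational map $f\colon V\dashrightarrow X$ from a smooth variety induces a map $f_*\colon V(K)\to X(K)/R$, with the following properties.
\begin{enumerate}
\item If $f$ is defined at $a$, then $f_*(a)$ is the class of $f(a)$.
\item If $g\colon V'\to V$ is a morphism of smooth varieties whose image meets the domain of $f$, then $(fg)_*=f_*g$.
\item If $U\subset\A^m$ is open and $g\colon U\to V$ is any morphism, then $f_*$ is constant on $g(U(K))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Resolve $f$ by a sequence $\widetilde V\to V$ of blowups with smooth centres. The fibres of each blowup are projective spaces. Hence points over any field lift to $\widetilde V$, and so do morphisms from open subsets of $\PP^1$. By induction, any two lifts of $a\in V(K)$ are $R$-equivalent. Let $f_*(a)$ be the class of their images in $X$. Then (i) is clear, and (iii) follows on restricting to lines in $\A^m$. For (ii), choose a formal arc in $V'$, centred at the given point, whose generic point maps to the domain of $f$. Both sides are the class of the limit of $fg$ along this arc.
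\end{proof}

In particular, $\circ$ induces a composition law on $X(K)/R$ which is compatible with that of every smooth plane section $E$. It follows that $R$-equivalence on $X$ restricts to a translation-invariant relation on $E(K)$. Given an origin $O\in E(K)$, its classes are therefore the cosets of a subgroup, which we denote by $N_E$.

\subsection{The trace map}
Let $\calH_d(X)$ parametrise pairs $\xi=(p,f)$, where $p\in K[t]$ is monic of degree $d$ and $f\colon\Spec K[t]/(p)\to X$ is a morphism. This is a Weil restriction of $X$ along a finite flat cover of $\A^d$, so it is a smooth variety. Each $\xi$ has an associated zero-cycle $Z(\xi)$ of degree $d$. When $p$ is separable, we view $\xi$ geometrically as a set of pairs $(t_i,P_i)\in\A^1\times X$.

\begin{proposition}\label{prop:trace}
Let $O\in X(K)$ and $d\geq1$, and set $\mu_d=(-2)^{d-1}$. There exist a dense open subset $\calH_d^\circ\subset\calH_d(X)$, a morphism $\tau_d\colon\calH_d^\circ\to X$ and an integer $m_d$ with the following properties.
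\begin{enumerate}
\item For $\xi\in\calH_d^\circ(K)$, we have $[\tau_d(\xi)]-[O]\equiv\mu_d\left(Z(\xi)-d[O]\right)$.
\item For each smooth plane section $E$ through $O$, the set $\calH_d^\circ$ meets $\calH_d(E)$, and on the intersection we have $\tau_d(\xi)=\mu_d\sum_iP_i+m_d\theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $d\geq2$, we construct a rational map $s_d^O\colon\calH_d(X)\dashrightarrow\calH_{d-1}(X)$. Lift $O$ and the $P_i$ to vectors, and put $a_{i0}=F(P_i,P_i,O)$ and $a_{ij}=F(P_i,P_i,P_j)$. Consider the linear system
\begin{equation}\label{eqn:system}
a_{i0}+\sum_{j\neq i}\frac{a_{ij}c_j}{t_i-t_j}=0,\qquad1\leq i\leq d,
\end{equation}
and, given a solution $(c_j)$, the curve
$$
x(t)=O+\sum_{j=1}^d\frac{c_jP_j}{t-t_j}.
$$
The function $F(x(t))$ vanishes at infinity, and by \eqref{eqn:system} its poles are at most simple. Thus $F(x(t))=g(t)/p(t)$ with $\deg g\leq d-1$.

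Call $\xi$ \emph{regular} if \eqref{eqn:system} has a unique solution, no $c_j$ is zero, and $g$ has exactly $d-1$ distinct roots, none of which is a root of $p$. This is an open condition. When it holds, $x$ has no zero, since a zero would be a triple root of $g$. So $x$ is a rational curve of degree $d$. Let $s_d^O(\xi)$ consist of the roots of $g$ and their images under $x$. It is independent of the lifts and of the ordering, so $s_d^O$ is defined over $K$. Intersecting the curve with $X$ gives
\begin{equation}\label{eqn:residual}
[O]+2Z(\xi)+Z(s_d^O(\xi))=dh.
\end{equation}
If $\xi\in\calH_d(E)$, then the curve lies in the plane of $E$, and \eqref{eqn:residual} holds in $\Pic E$.

We claim that, for every $O\in E$, regular elements of $\calH_d(E)$ exist and $s_d^O\colon\calH_d(E)\dashrightarrow\calH_{d-1}(E)$ is dominant. Granting this, we may compose $s_d^O,\dots,s_2^O$ with the projection $\calH_1(X)=\A^1\times X\to X$ to obtain $\tau_d$. Both properties then follow from \eqref{eqn:residual}.

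To prove the claim, we take $K$ algebraically closed and use induction on $d$. If $d=2$ and $P_1,P_2$ are general, then $x$ parametrises a smooth conic through $O$ tangent to $E$ at $P_1$ and $P_2$. The residual point $2\theta-2P_1-2P_2$ is general, and translating $t_1$ and $t_2$ together translates its parameter. So the claim holds.

Let $d\geq3$. Choose $P_d\in E$ with $OP_d$ transverse, and let $\xi^0=\{(t_i,P_i)\}_{i<d}$ be regular for the base point $P_d$, with coefficients $c_j^0$ and curve $x^0$. As $F(x^0(t))$ has a simple zero at infinity, $b=\sum_{j<d}a_{dj}c_j^0$ is non-zero. Working over $K((\varepsilon))$, put
$$
t_d=\varepsilon^{-1},\qquad c_d=-\lambda\varepsilon^{-2},\qquad c_j=\gamma_j\varepsilon^{-1}\quad(j<d).
$$
Then \eqref{eqn:system} becomes
$$
\varepsilon a_{i0}+\sum_{j\neq i,d}\frac{a_{ij}\gamma_j}{t_i-t_j}+\frac{a_{id}\lambda}{1-\varepsilon t_i}=0\quad(i<d),\qquad a_{d0}+\sum_{j<d}\frac{a_{dj}\gamma_j}{1-\varepsilon t_j}=0.
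$$
At $\varepsilon=0$, the unique solution is $\lambda=\lambda_0:=-a_{d0}/b\neq0$ and $\gamma_j=\lambda_0c_j^0$. Hence there is a unique solution over $K[[\varepsilon]]$, and as $\varepsilon\to0$ we have
$$
\varepsilon x(t)\to\lambda_0x^0(t),\qquad x(s\varepsilon^{-2})\to O-\lambda_0P_d/s.
$$
By Hensel's lemma, $g$ has $d-2$ simple roots tending to those for $\xi^0$. It has one more root, of order $\varepsilon^{-2}$, whose image tends to $O\circ P_d$. So $\xi$ is regular.

Let $\Xi\subset(\PP^1\times E)^{d-1}$ be the closure of the set of orderings of values of $s_d^O$. It contains the limits $\left(s_{d-1}^{P_d}(\xi^0),(\infty,O\circ P_d)\right)$. By induction, these are dense in the divisor on which the last parameter is infinite. No component of $\Xi$ lies in this divisor, so $\Xi$ is the whole space.
\end{proof}

\begin{corollary}\label{cor:trace}
Let $L/K$ be an extension of degree $d$, and let $E$ be a smooth plane section through $O\in X(K)$. There exist an open subset $\Omega\subset\Res_{L/K}X$ meeting $\Res_{L/K}E$ and a morphism $\tau\colon\Omega\to X$ such that
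$$
[\tau(P)]-[O]\equiv\Tr_{L/K}([P]-[O])\quad\textrm{for all }P\in\Omega(K),
$$
and such that $\tau=\mu_d\Tr_{L/K}+m_d\theta$ on $\Omega\cap\Res_{L/K}E$.
\end{corollary}
\begin{proof}
The minimal polynomials of primitive elements of $L$ are Zariski dense in $\A^d$. Restrict $\tau_d$ to the fibre over a general one, and note that $\mu_d$ is congruent to $1$ modulo $3$.
\end{proof}

\subsection{From rational equivalence to $R$-equivalence}

\begin{proposition}\label{prop:abel}
Let $E$ be a smooth plane section with origin $O$, and let $P\in E(K)$. If $P\equiv O$ on $X$, then $2^jP\in N_E$ for some $j\geq0$.
\end{proposition}
\begin{proof}
Call a finite $K$-scheme \emph{curvilinear} if it embeds in $\A^1$. Given such a scheme $D$ of length $d$ and a morphism $f\colon D\to X$, an embedding gives a point of $\calH_d(X)$. Let $\cl(D,f)\in X(K)/R$ be its image under $(\tau_d)_*$. The embeddings form an open subset of an affine space, so this is well defined by Lemma \ref{lem:spec}(iii).

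Suppose that $(D,f)$ and $(D',f')$ are curvilinear fibres of a finite flat family over an open subset of $\A^1$. Some function on the total space embeds both fibres, hence embeds all fibres over a neighbourhood of the two points. So $\cl(D,f)=\cl(D',f')$.

We deduce that $\cl(D,f)$ depends only on the cycle $f_*[D]=\sum m_x[x]$. Indeed, each component of $D$ has the form $\Spec L[\varepsilon]/(\varepsilon^m)$, and the substitution $\varepsilon\mapsto s\varepsilon$ deforms $f$ to a map which factors through $\Spec L$. The part of $D$ over $x$ is then $\Spec K(x)[t]/(p_x)$, with $p_x$ monic of degree $m_x$, and we may deform $p_x$ linearly to $t^{m_x}$. Thus $\cl(Z)$ is defined for every non-zero effective cycle $Z$.

Replacing $P$ by $2P$, we may assume that $[P]=[O]$ in $\CH_0(X)$ and that $P\neq O$. Then there are a disjoint union $C$ of smooth projective curves, a morphism $C\to X$ and a finite morphism $C\to\PP^1$ with two fibres pushing forward to $[P]+Z$ and $[O]+Z$, where $Z$ is effective. It follows that
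\begin{equation}\label{eqn:cl}
\cl([P]+Z')=\cl([O]+Z')
\end{equation}
for every $Z'\geq Z$.

Consider polynomial vectors $x(t)$ of degree $e$ which have no zero and whose leading coefficient is not a zero of $F$. They form an open subset of an affine space. Each gives a cycle $Z_x$ of degree $3e$, cut out by $F(x(t))=0$, and for $Z'=Z_x$ both sides of \eqref{eqn:cl} are independent of $x$. By interpolation, we may choose $e$ and $x$ with $Z_x\geq Z$. So \eqref{eqn:cl} holds for $Z'=Z_x$ for all $x$ of this degree. Now take $x$ in the plane of $E$. By Proposition \ref{prop:trace}(ii) and Lemma \ref{lem:spec}(ii), the two sides are represented by points of $E(K)$ which differ by $\mu_{3e+1}P$.
\end{proof}

\section{Separating classes}\label{sec:sep}
From now until the end of Section \ref{sec:lgp}, we assume that $k$ is a number field, that $n\geq3$ and that $X(k)\neq\emptyset$. In this section we show that the class of a rational point is a locally constant function of its position at finitely many places.

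\subsection{Closures of classes}
Let $S$ be a finite set of places.

\begin{lemma}\label{lem:open}
Let $\calC\subset X(k)$ be a union of $R$-equivalence classes. Each point of the closure of $\calC$ in $X(k_S)$ is an interior point of the closure of one of these classes. In particular, the closure of $\calC$ is open, and every $R$-equivalence class is Zariski dense.
\end{lemma}
\begin{proof}
By \cite{KOL02}, $X$ is unirational, so there is a smooth morphism $\phi\colon U\to X$ from a dense open subset of an affine space. The set $\phi(U(k))$ lies in one $R$-equivalence class. It is Zariski dense in $X$ and dense in the open set $\phi(U(k_S))$.

Let $a=(a_v)$ lie in the closure of $\calC$. Choose $O\in\phi(U(k))$ such that every line $Oa_v$ is transverse. Take $P\in\calC$ close to $a$, and put $Q=P\circ O$. Then $Q\circ a$ is close to $O$, so the involution $y\mapsto Q\circ y$ maps a neighbourhood of $a$ homeomorphically onto an open subset of $\phi(U(k_S))$. If $B\in\phi(U(k))$, then $Q\circ B$ is $R$-equivalent to $Q\circ O=P$. Hence the class of $P$ is dense in this neighbourhood.
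\end{proof}

\begin{lemma}\label{lem:exchange}
Suppose further that $\calC$ is stable under $\circ$, and let $H$ be its closure.
\begin{enumerate}
\item Fix $v\in S$, and write points of $X(k_S)$ as pairs whose first entry is the component at $v$. If $(x,a)$, $(y,a)$ and $(x,b)$ lie in $H$, then so does $(y,b)$.
\item If $E$ is a smooth plane section with origin $O\in\calC$, then $H\cap E(k_S)$ is an open subgroup of $E(k_S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $H$ is open and closed, and it is stable under $\circ$ for pairs which span a transverse line at each place. Such pairs are dense, so we may assume transversality throughout. Then (i) follows from the identity
\begin{equation}\label{eqn:exchange}
(x,a)\circ\big((y,a)\circ(x,b)\big)=(y,b).
\end{equation}
For (ii), use $x+y=O\circ(x\circ y)$ and $-x=\theta\circ x$.
\end{proof}

\subsection{Cubic surfaces}
Let $Y$ be a smooth cubic surface with a rational point over a field $K$, and let $T_Y$ be the torus with character group $\Lambda=\Pic Y_{\overline K}$. There is a homomorphism $A_0(Y)\to\mathrm H^1(K,T_Y)$ compatible with field extensions \cite{BLO,CTS81}. We use two theorems of Colliot-Th\'el\`ene \cite{CT83}: this map is injective when $K$ is a number field, and $A_0(Y)=0$ when $K$ is $p$-adic and $Y$ has good reduction.

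The cocycle argument below is the one used for generic tori (cf.\ \cite{KLY}).

\begin{lemma}\label{lem:surface}
Let $Y$ be a smooth cubic surface over $k$ with $Y(k)\neq\emptyset$. If the Galois group of its $27$ lines is $W=W(E_6)$, then $A_0(Y)\to\prod_vA_0(Y_v)$ is injective.
\end{lemma}
\begin{proof}
It suffices to show that $\mathrm H^1(k,T_Y)$ has no non-zero everywhere locally trivial class. By Poitou--Tate duality, we may prove this instead for $\mathrm H^2(k,\Lambda)=\mathrm H^1(k,\Lambda\otimes\Q/\Z)$. By Chebotarev's theorem, a locally trivial class comes from a cocycle $\gamma$ on $W$ which is a coboundary on each cyclic subgroup.

Let $\alpha_1,\dots,\alpha_6$ be simple roots, with reflections $s_i(y)=y+(y\cdot\alpha_i)\alpha_i$. Then $\gamma(s_i)=a_i\alpha_i$ with $a_i\in\Q/\Z$. As the $\alpha_i$ are linearly independent, there is $y\in\Lambda\otimes\Q/\Z$ with $y\cdot\alpha_i=a_i$ for all $i$. The coboundary of $y$ agrees with $\gamma$ on the generators $s_i$, so $\gamma$ is a coboundary.
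\end{proof}

\begin{lemma}\label{lem:norm}
Let $E$ be a smooth plane cubic over a $p$-adic field $K$, given by an integral equation whose reduction is a reduced curve. Suppose that $Q,Q'\in E(K)$ reduce to smooth points of the same irreducible component. Then, for every finite unramified extension $L/K$, the class $[Q]-[Q']$ lies in $\Tr_{L/K}\Pic^0(E_L)$.
\end{lemma}
\begin{proof}
The integral model $\mathcal E$ is normal, and $\Pic^0_{\mathcal E/\calO_K}$ is a smooth separated group scheme with connected fibres \cite[\S9.4, Thm.~2]{BLR}. The divisor $[Q]-[Q']$ has degree zero on each geometric component of the special fibre, so it gives an integral point of this group. The kernel of the unramified trace is also smooth with connected fibres. By Lang's theorem and Hensel's lemma, the trace is therefore surjective on integral points.
\end{proof}

\subsection{Choosing a surface through two points}
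Over $\overline k$, a general $3$-plane containing a given line $\ell$ cuts out a smooth surface on $X$. Away from $\ell$, this is Bertini's theorem. If $\ell\not\subset X$, then we need only avoid finitely many tangent hyperplanes. If $\ell\subset X$, then the partial derivatives of $F$ restrict to a base-point-free system of quadrics on $\ell$, and two general members have no common zero.

By spreading out, the same statement holds modulo almost all primes. Further, smoothness is the non-vanishing of a polynomial of bounded degree in two vectors spanning the $3$-plane with $\ell$. We may therefore fix a finite set $S$, containing the archimedean places, such that for each $v\notin S$:
\begin{itemize}
\item $X$ has good reduction at $v$, and the residue field has more than $12$ elements;
\item over each finite extension of the residue field, every line lies in a rational $3$-plane which cuts out a smooth surface on the reduction of $X$.
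\end{itemize}
These conditions persist over finite extensions of $k$.

\begin{proposition}\label{prop:sep}
For every finite extension $M/k$, the map $X(M)\to\CH_0(X_M)$ extends to a locally constant map on the closure of $X(M)$ in $X(M_S)$.
\end{proposition}
\begin{proof}
We may take $M=k$. By Lemma \ref{lem:open}, the closures of the rational equivalence classes in $X(k)$ are open and cover the closure of $X(k)$. Suppose that the closures of two classes $\calC$ and $\calC'$ meet. We must show that $\calC=\calC'$.

The intersection of the closures is open. It therefore contains points $(x_v)$ and $(x_v')$ such that, for each $v\in S$, the points $x_v$ and $x_v'$ are distinct and lie on a smooth plane section $E_v$ with
\begin{equation}\label{eqn:six}
[x_v]-[x_v']\in6\Pic^0(E_v).
\end{equation}
Multiplication by $6$ is \'etale in families, so \eqref{eqn:six} survives small perturbations of the points and the plane. Choose $Q\in\calC$ close to $(x_v)$ and $Q'\in\calC'$ close to $(x_v')$. Such pairs are Zariski dense in $X\times X$. We may thus assume that $\ell=QQ'$ lies in a plane which is the axis of a Lefschetz pencil on a smooth three-dimensional linear section of $X$.

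Let $V$ be the quotient of $k^{n+2}$ by the subspace defining $\ell$. A point $e=[e_1,e_2]$ of $\PP(V\oplus V)=\PP^{2n-1}$ with $e_1,e_2$ independent gives a $3$-plane containing $\ell$, hence a section $Y_e$ of $X$. Let $U$ be the set of such $e$ for which, geometrically,
\begin{enumerate}[label=(\alph*)]
\item the smooth locus of $Y_e$ contains two disjoint lines, and
\item some plane through $\ell$ cuts out a smooth cubic curve on $Y_e$.
\end{enumerate}
Lines in the smooth locus have normal bundle $\calO(-1)$ and deform uniquely with the surface, so $U$ is open.

Each member of our Lefschetz pencil satisfies (a) and (b), since it is smooth or has a single node, and the base curve is smooth. So the locus in $\mathrm{Gr}(2,V)$ where (a) or (b) fails misses a complete curve. Non-zero effective divisors on a Grassmannian are ample, so this locus has codimension at least $2$. The dependent pairs $e_1,e_2$ have codimension $n-1\geq2$. Hence the complement of $U$ has codimension at least $2$.

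The monodromy group of the pencil on the $27$ lines is $W(E_6)$. Indeed, the vanishing cycles are conjugate and span a space of rank $6$, and $E_6$ has no proper irreducible root subsystem of this rank. Therefore the set $\Theta$ of $e\in U(k)$ for which $Y_e$ is singular or has a smaller Galois group is thin.

Choose a finite set $S'\supset S$ such that $U$ extends to an open subscheme $\calU$ of projective space over the $S'$-integers, on whose fibres (a) and (b) hold, with $\calU(\calO_v)\neq\emptyset$ for $v\notin S'$. We impose the following non-empty open conditions on $e$.
\begin{itemize}
\item For $v\in S$, the plane spanned by $\ell$ and $e_1$ is close to the plane of $E_v$.
\item For $v\in S'\setminus S$, the surface $Y_e$ has good reduction. This is possible by the choice of $S$.
\item For a finite set $T$ disjoint from $S'$, the point $e$ lies in an open subset of $\prod_{v\in T}\calU(\calO_v)$ which misses $\Theta$. Such a $T$ exists by the argument of \cite[\S\S3.5--3.6]{SER}, in the form for integral points given in \cite[\S2.3]{NS}.
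\end{itemize}
The complement of a subset of codimension at least $2$ in projective space has rational points which satisfy any finite collection of non-empty open local conditions and are integral at all other places, provided that integral points exist locally there. This follows from Ekedahl's sieve \cite{EKE}; see \cite[\S3]{BBL}. So there is $e\in U(k)$ satisfying our conditions, with $e\in\calU(\calO_v)$ for all $v\notin S'$. Put $Y=Y_e$.

We check that $z=[Q]-[Q']$ vanishes in every $A_0(Y_v)$. For $v\in S$, this follows from \eqref{eqn:six} and Lemma \ref{lem:basic}(i). For $v\in S'\setminus S$, it follows from good reduction. Let $v\notin S'$. By (a), $Y$ contains two disjoint lines over an unramified extension $L/k_v$, so $Y_L$ is rational and $A_0(Y_L)=0$. By (b), at most $12$ planes through $\ell$ give singular curves on the reduction of $Y$. Hence $Q$ and $Q'$ lie on a plane section of $Y_v$ with good reduction. By Lemma \ref{lem:norm}, $z$ is a trace from $A_0(Y_L)$, so it vanishes.

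Lemma \ref{lem:surface} now gives $z=0$ in $A_0(Y)$, and so $\calC=\calC'$.
\end{proof}

\section{The local-global principle}\label{sec:lgp}
In this section we prove Theorem \ref{thm:main}, keeping the set $S$ fixed above. Since $A_0(X)$ is killed by $6$, we may treat the primes $3$ and $2$ separately. Both cases use the following observation.

\begin{lemma}\label{lem:algebraic}
If $z\in\CH_0(X)$ vanishes over $k_v$, then it vanishes over a number field $M$ with $k\subset M\subset k_v$.
\end{lemma}
\begin{proof}
The class vanishes over a smooth finitely generated $k$-subalgebra of $k_v$. By the implicit function theorem, the spectrum of this algebra has a $k_v$-point which is algebraic over $k$. Specialise at that point.
\end{proof}

\subsection{The prime $3$}

\begin{proposition}\label{prop:three}
If $z$ lies in the kernel of \eqref{eqn:loc}, then $z\equiv0$.
\end{proposition}
\begin{proof}
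Fix $O\in X(k)$. We have $[P\circ Q]-[O]\equiv-([P]-[O])-([Q]-[O])$, and $R$-equivalence classes are Zariski dense. Hence the classes $[P]-[O]$ form a subgroup of $A_0(X)\otimes\Z[1/2]$. By Corollary \ref{cor:trace} and the same density over finite extensions, it is the whole group. So $z\equiv[P]-[O]$ for some $P\in X(k)$. Moving $P$ in its class, we may assume that $O$ and $P$ lie on a smooth plane section $E$.

For a finite extension $M/k$, let $H_M\subset X(M_S)$ be the closure of the set $\{Q\in X(M):Q\equiv O\}$. Lemma \ref{lem:exchange} applies to $H_M$. In particular, $G=H_k\cap E(k_S)$ is an open subgroup. We claim that, for each $v\in S$ and all large $j$, the element with component $2^jP$ at $v$ and $O$ elsewhere lies in $G$.

If $v$ is archimedean, then $2P$ lies in the identity component of $E(k_v)$, and the claim is clear. Let $v$ be finite. By Lemma \ref{lem:algebraic} and Proposition \ref{prop:abel}, some multiple $P'=2^iP$ is $R$-equivalent to $O$ over a number field $M\subset k_v$. Let $w$ be the induced place of $M$, and write points of $X(M_S)$ with the component at $w$ first.

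Take a chain $O=R_0,\dots,R_m=P'$ in which consecutive points lie on an image of $\PP^1_M$. Weak approximation on $\PP^1_M$ shows that $(R_{l+1},R_l)$ and $(R_l,R_l)$ lie in $H_M$. By Lemma \ref{lem:exchange}(i) and induction, $(R_l,O)\in H_M$ for all $l$. Thus $\eta=(P',O)$ lies in $H_M$.

Let $\tau$ and $\Omega$ be given by Corollary \ref{cor:trace} for $M/k$, and put $d=[M:k]$. By continuity, $\tau$ maps $H_M\cap\Omega(k_S)$ into $H_k$. Choose $\eta_1,\eta_0\in E(M_S)\cap\Omega(k_S)$ close to $\eta$ and to $O$ respectively. They lie in the open set $H_M$, so
$$
\mu_d\Tr_{M/k}(\eta_1-\eta_0)=\tau(\eta_1)-\tau(\eta_0)\in G.
$$
As $G$ is closed, it contains $\mu_d\Tr_{M/k}(\eta)$. Since $M_w=k_v$, this element has component $\mu_dP'$ at $v$ and $O$ elsewhere, proving the claim.

Summing over $v$, we see that the rational point $2^jP$ lies in $H_k$ for large $j$. By Proposition \ref{prop:sep}, we have $2^jP\equiv O$, and so $z\equiv0$.
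\end{proof}

\subsection{The prime $2$}
The trace map multiplies by a power of $2$, so a different argument is needed here. Assume in this subsection that $X$ contains a line, and take $O\in X(k)$ on it. Then $h=3[O]$, and $A_0(X_M)$ is killed by $2$ for every $M$. Harari \cite{HAR} proved that a smooth cubic hypersurface of dimension at least $3$ over a number field satisfies weak approximation if it contains a line (see also \cite[\S1]{SJ}). By Proposition \ref{prop:sep}, the map $P\mapsto[P]-[O]$ therefore extends to a locally constant map
$$
\psi_M\colon X(M_S)\to A_0(X_M)
$$
for each finite extension $M/k$. We have $\psi_M(a\circ b)=\psi_M(a)+\psi_M(b)$ for transverse pairs.

For a place $w$ of $M$ above $S$ and $x\in X(M_w)$, let $e_w(x)$ be the value of $\psi_M$ at the point with component $x$ at $w$ and $O$ elsewhere. By \eqref{eqn:exchange} and local constancy,
\begin{equation}\label{eqn:sum}
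\psi_M(a)=\sum_we_w(a_w).
\end{equation}
It follows that $e_w(x\circ y)+e_w(x)+e_w(y)$ is independent of the transverse pair $x,y$. Moreover, for a finite extension $M'/M$, the density of $X(M)$ gives
\begin{equation}\label{eqn:res}
e_w(x)|_{M'}=\sum_{w'\mid w}e_{w'}(x).
\end{equation}

\begin{lemma}\label{lem:mackey}
Let $M'/M$ be finite, and let $w'\mid w$ satisfy $M'_{w'}=M_w$. Then $\Tr_{M'/M}e_{w'}(x)=e_w(x)$ for all $x\in X(M_w)$.
\end{lemma}
\begin{proof}
Suppose first that $M'/M$ is quadratic. For general $P\in X(M')$ with conjugate $\overline P$, we have $\Tr([P]-[O])=[P\circ\overline P]-[O]$. Hence $\Tr\psi_{M'}(a)=\psi_M(a\circ\overline a)$ for general $a\in X(M'_S)$. Apply this to two points which agree away from $w$ and have components $(x,y)$ and $(x',y)$ at the two places above $w$, with $w'$ listed first. Adding the results gives
$$
\Tr\big(e_{w'}(x)+e_{w'}(x')\big)=e_w(x\circ y)+e_w(x'\circ y)=e_w(x)+e_w(x').
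$$
Letting $x'$ tend to $O$ proves the quadratic case.

Next let $L/M$ be Galois, and let $u$ be a place of $L$ above $w$, with decomposition group $D$. We also write $u$ for its restrictions to subfields. The class $\beta=\Tr_{L^D/M}e_u(x)$ does not depend on $u$, since any two choices are conjugate. We show that $\beta=e_w(x)$.

Let $M_0$ be the fixed field of a Sylow $2$-subgroup $\Pi$. Given a place $w_0$ of $M_0$ above $w$, choose $u$ above $w_0$ and put $D'=D\cap\Pi$. Then $L^{D'}/M_0$ is a tower of quadratic extensions in which $u$ has local degree one. The quadratic case gives $e_{w_0}(x)=\Tr_{L^{D'}/M_0}e_u(x)$. On the other hand, $u$ is the only place of $L^{D'}$ above its restriction to $L^D$. By \eqref{eqn:res}, we obtain
$$
\Tr_{M_0/M}e_{w_0}(x)=[D:D']\beta.
$$
Here $[D:D']$ is the local degree of $w_0$ over $w$. Summing over $w_0$ and using \eqref{eqn:res} again gives $[M_0:M]e_w(x)=[M_0:M]\beta$. This degree is odd, so $\beta=e_w(x)$.

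In general, choose $L\supset M'$ and $u\mid w'$. Then $M'\subset L^D$, and we apply the preceding result to both $L/M'$ and $L/M$.
\end{proof}

\begin{proposition}\label{prop:two}
If $X$ contains a line, then \eqref{eqn:loc} is injective.
\end{proposition}
\begin{proof}
Let $v\in S$, let $K/k_v$ be finite and let $x\in X(K)$. Choose a number field $M\supset k$ which is dense in $K$, with induced place $w$, and set
$$
\epsilon_K(x)=\Tr_{M/k}e_w(x)\in A_0(X).
$$
This is independent of $M$, by Lemma \ref{lem:mackey} applied to a compositum inside $K$. It is locally constant in $x$. For a finite extension $K'/K$, there is an extension $M'/M$ of the same degree which is dense in $K'$, so \eqref{eqn:res} gives
\begin{equation}\label{eqn:degree}
\epsilon_{K'}(x)=[K':K]\epsilon_K(x).
\end{equation}
Define a homomorphism $\epsilon_v$ on the zero-cycles of $X_v$ by sending a closed point $x$ to $\epsilon_{k_v(x)}(x)$. Applying \eqref{eqn:sum} over the residue fields of closed points of $X$, we find that
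\begin{equation}\label{eqn:decomp}
z-(\deg z)[O]=\sum_{v\in S}\epsilon_v(z)\quad\textrm{in }A_0(X)
\end{equation}
for every zero-cycle $z$ on $X$. It therefore suffices to show that $\epsilon_v(z)=0$ if $z$ is rationally trivial over $k_v$.

By Lemma \ref{lem:algebraic}, such a $z$ is rationally trivial over a number field $M\subset k_v$. The map $\epsilon_v$ is the trace of the corresponding map for the ground field $M$, so we may assume that $M=k$. Then $z=Z_0-Z_\infty$, where $Z_s=f_*g^*[s]$ for a disjoint union $C$ of smooth projective curves, a morphism $f\colon C\to X$ and a finite morphism $g\colon C\to\PP^1$.

For $u\in S$, the function $s\mapsto\epsilon_u(Z_s)$ is locally constant on $\PP^1(k_u)$. Indeed, as $s'$ tends to $s$, the closed points of $g^*[s']$ cluster around those of $g^*[s]$, and the degree of each cluster is preserved. By Krasner's lemma, the residue field of a point in a cluster contains that of its limit. Only finitely many fields occur, so the assertion follows from \eqref{eqn:degree} and the local constancy of the maps $\epsilon_K$.

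By \eqref{eqn:decomp}, the sum $\sum_{u\in S}\epsilon_u(Z_s)$ is independent of $s\in\PP^1(k)$. Weak approximation on $\PP^1$ now shows that each summand is constant. In particular, $\epsilon_v(z)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $z$ lie in the kernel of \eqref{eqn:loc}. By Proposition \ref{prop:three}, we have $2z=0$. One of the $27$ lines on a smooth surface section is defined over an extension $k_1/k$ of odd degree. By Proposition \ref{prop:two}, the class $z$ vanishes over $k_1$. Hence $[k_1:k]z=0$, and so $z=0$.
\end{proof}

\section{Dimension at least five}
In this section we compute the local groups for $n\geq5$ and prove Theorem \ref{thm:five}.

\subsection{Anisotropic cubic forms}
Let $K$ be a $p$-adic field with quadratic closure $\Kq$. The value group $\Gamma=|\Kq^\times|$ is $2$-divisible and dense in $\R_{>0}$, and $\Gamma^{1/3}/\Gamma\cong\Z/3\Z$. The residue field $\kappa$ of $\Kq$ is an infinite algebraic extension of a finite field, and it has a unique cubic extension $\kappa'$.

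Let $c$ be a cubic form on a $K$-vector space $W$ with no non-trivial zero in $\widetilde W=W\otimes\Kq$. Put $\|e\|=|c(e)|^{1/3}$. The \emph{weight} of $e\neq0$ is the class of $\|e\|$ in $\Z/3\Z$.

\begin{lemma}\label{lem:aniso}
The function $\|\cdot\|$ is an ultrametric norm, and there is an orthogonal decomposition $\widetilde W=W_0\oplus W_1\oplus W_2$ with the following properties.
\begin{enumerate}
\item Each $W_i$ has an orthogonal basis $e_1,\dots,e_m$ of vectors of weight $i$ and equal norm, with $0\leq m\leq3$.
\item If $m\geq2$, then the reduction of $c/c(e_1)$ in this basis is a product of three distinct conjugate linear forms over $\kappa'$, which are independent if $m=3$. The field of definition of each of its projective zeros contains $\kappa'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The restriction of $c$ to a two-dimensional subspace is irreducible, so its Newton polygon is a segment. This gives the ultrametric inequality. Choose an orthogonal basis of $W$ over $K$, scaled so that vectors of the same weight have the same norm, and let $W_i$ be spanned by those of weight $i$. The coefficients of $c/c(e_1)$ on $W_i$ are integral, as one sees from the Newton polygons and from the values at sums of three basis vectors.

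The reduction is anisotropic over the finite residue field of $K$. By Chevalley's theorem, $m\leq3$, and an anisotropic cubic in at most three variables over a finite field is the norm of a linear form from the cubic extension. This gives (ii). The reduction remains anisotropic over $\kappa$, so the basis remains orthogonal over $\Kq$. Vectors of different weights have different norms, so the sum is orthogonal.
\end{proof}

We will also use the following consequence of the fact that $\Gamma$ is dense and $\kappa$ is infinite. Suppose that a form $g$ of degree $\delta$ satisfies $|g(e)|\leq\|e\|^\delta$ on a subspace containing $u_1,\dots,u_m$. Then
\begin{equation}\label{eqn:gauss}
g\Big(\sum z_ju_j\Big)=\sum_\alpha g_\alpha z^\alpha\quad\textrm{with}\quad|g_\alpha|\leq\prod_j\|u_j\|^{\alpha_j}.
\end{equation}
The inequality is strict whenever its right-hand side is positive and lies outside $\Gamma$.

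\begin{lemma}\label{lem:line}
Suppose that $\dim W\geq5$. Let $q$ be a quadratic form on $W$, and let $L/K$ be the unramified cubic extension. Then $q$ and $c$ have a common non-trivial zero over an extension of $L\Kq$ of degree at most $2$.
\end{lemma}
\begin{proof}
It suffices to find a common zero over an extension of $\Kq$ of degree at most $6$ whose residue field contains $\kappa'$. If some $W_i$ has dimension $3$, then B\'ezout's theorem and Lemma \ref{lem:aniso}(ii) provide one in $W_i$.

Otherwise, two of the summands, say $W'$ and $W''$, have dimension $2$. If $q$ vanishes on either, then we take a zero of $c$ there. If not, then the maxima of $|q(e)|/\|e\|^2$ on $W'$ and on $W''$ are distinct, as they differ modulo $\Gamma$. Suppose that the larger is attained at $u\in W''$.

Restrict to $W'\oplus\Kq u$, and rescale over $\overline K$ to obtain coordinates $(z_1,z_2,s)$ for a basis of vectors with $|c|=1$, scaling both basis vectors of $W'$ by the same factor. By \eqref{eqn:gauss}, the reduction of $c$ is $\overline c(z_1,z_2)+\gamma s^3$, with $\gamma\neq0$ and $\overline c$ separable. This is irreducible by Eisenstein's criterion. The reduction of a primitive multiple of $q$ is divisible by $s$. The two reductions meet properly, so each of their intersection points lifts to one of the six common zeros. A zero lifting a solution of $s=\overline c(z_1,z_2)=0$ has the required property.
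\end{proof}

\subsection{Vanishing over $p$-adic fields}

\begin{proposition}\label{prop:local}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq5$ over a $p$-adic field $K$, with $X(K)\neq\emptyset$. Then $A_0(X)=0$.
\end{proposition}
\begin{proof}
Quadratic forms in five variables over $p$-adic fields are isotropic, so $A_0(X)$ is killed by $3$ by Lemma \ref{lem:basic}(i). As $K$ is arbitrary, it suffices to show that $P_1\equiv P_2$ for all $P_1,P_2\in X(K)$. Suppose otherwise.

The line $\ell=P_1P_2$ is then transverse, and $P_1$, $P_2$ and $P_3=P_1\circ P_2$ are pairwise inequivalent under $\equiv$, even over $\Kq$. Choose coordinates $(x,y,e)$, with $e$ in the $n$-dimensional space $W$ defining $T_{P_1}\cap T_{P_2}$, such that
$$
F=xy(x+y+l(e))+xq_1(e)+yq_2(e)+c(e),
$$
with $P_1=(1,0,0)$, $P_2=(0,1,0)$ and $P_3=(1,-1,0)$. On the pairwise intersections of the three tangent hyperplanes, $F$ restricts to $c$, $c-lq_1$ and $c-lq_2$. By Lemma \ref{lem:basic}(ii), these three forms are anisotropic over $\Kq$. We give $\widetilde W$ the norm defined by $c$.

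A common zero of $q_1$ and $c$ gives a line on $X$ through $P_1$. By Lemmas \ref{lem:line} and \ref{lem:basic}(iii), all points of $X(L\Kq)$ are equivalent under $\equiv$. Applying Lemma \ref{lem:norm} over finite subextensions of $\Kq$, we obtain the following.
\begin{itemize}
\item[$(\ast)$] If a smooth plane section over $\Kq$ has an integral equation with reduced reduction, and two of its $\Kq$-points $Q,Q'$ reduce to smooth points of the same component, then $Q\equiv Q'$.
\end{itemize}

\emph{Step 1: planes through $\ell$.} We claim that each non-zero $e\in\widetilde W$ is of one of two types:
\begin{enumerate}[label=(\Roman*)]
\item $e$ has non-zero weight, and $|l(e)|$, $|q_1(e)|^{1/2}$, $|q_2(e)|^{1/2}$ are less than $\|e\|$;
\item $\|e\|$, $|q_1(e)|^{1/2}$, $|q_2(e)|^{1/2}$ are less than $|l(e)|$.
\end{enumerate}
If the maximum of these four numbers is not in $\Gamma$, then (I) holds. Otherwise, scale $e$ so that the maximum is $1$. The plane spanned by $\ell$ and $e$ cuts out the curve
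\begin{equation}\label{eqn:plane}
xy(x+y+l(e)z)+(xq_1(e)+yq_2(e))z^2+c(e)z^3=0.
\end{equation}
A small perturbation of $e$ makes it smooth without changing its reduction. The reduction meets $z=0$ transversally in the three points $P_i$, which lie on distinct components by $(\ast)$. So it is the union of its tangent lines at these points, namely $xy(x+y+l(e)z)=0$. This gives (II).

\emph{Step 2: two vectors of opposite weights.} We distinguish two cases. In Case A, every vector has type (I), and we put $V=\widetilde W$. In Case B, some $e_0$ has type (II), and we put $V=\ker l$. In both cases, all non-zero vectors of $V$ have type (I). By Lemma \ref{lem:aniso}, we have $V=V'\oplus V''$, where the summands are non-zero and of opposite non-zero weights. We may take $\dim V''=3$ in Case A and $\dim V''\geq2$ in Case B.

Fix a non-zero $u\in V'$, and take coordinates on $V''$ for an orthogonal basis of vectors of norm $\|u\|^{-1}$. By \eqref{eqn:gauss}, the linear forms
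$$
b_i(w)=q_i(u+w)-q_i(u)-q_i(w)\qquad(i=1,2)
$$
on $V''$ have integral coefficients.

In Case B, their reductions vanish. To see this, scale so that $l(e_0)=1$. The anisotropic forms $c$ and $c-lq_i$ agree on $V$, and both have absolute value less than $1$ at $e_0$. Let $w$ be a basis vector, and apply \eqref{eqn:gauss} to each form with its own norm. In both, the coefficient of $z_0z_1z_2$ at $z_0e_0+z_1u+z_2w$ has absolute value less than $1$. The difference of these coefficients is $b_i(w)$.

Write $A=q_1(u)$ and $B=q_2(w)$, and consider the following equation for $w\in V''$:
\begin{equation}\label{eqn:w}
\big(c(u)-Al(u)\big)\big(c(w)-Bl(w)\big)=\big(1+b_1(w)+AB\big)\big(1+b_2(w)+AB\big).
\end{equation}
By (I) and \eqref{eqn:gauss}, it has integral coefficients and reduces to $G=0$, where
$$
G=(1+\overline b_1)(1+\overline b_2)-\overline c
$$
and $\overline c$ is the reduction of $c(u)c(w)$.

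The polynomial $G$ is geometrically irreducible. In Case B, this follows from Eisenstein's criterion applied to $s^3-\overline c$. In Case A, it is irreducible over $\kappa$ because $\overline c$ is. If it were geometrically reducible, then it would equal $(1+z_1)(1+z_2)(1+z_3)$ for independent linear forms $z_i$. Its quadratic part would then be irreducible, whereas that part is $\overline b_1\overline b_2$.

By the Lang--Weil estimate, $G=0$ has a smooth $\kappa$-point with $\overline c\neq0$. Hensel's lemma gives a solution $w$ of \eqref{eqn:w} with $\|w\|=\|u\|^{-1}$, for which both factors on the right are units.

\emph{Step 3: a twisted cubic.} Put
$$
\lambda=-\frac{c(u)-Al(u)}{1+b_1(w)+AB},
$$
so that $|\lambda|=\|u\|^3$, and consider the curve
$$
x(t)=1-\lambda Bt,\qquad y(t)=-At^2+\lambda t^3,\qquad e(t)=tu+\lambda t^2w.
$$
It has degree $3$ and passes through $P_1$ and $P_2$ at $t=0$ and $t=\infty$. On substituting in $F$, the terms in $t^2$ and $t^7$ cancel, and the coefficients of $t^3$ and $t^6$ are
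$$
\lambda\big(1+b_1(w)+AB\big)+c(u)-Al(u)
$$
and
$$
\lambda^2\big(1+b_2(w)+AB\big)+\lambda^3\big(c(w)-Bl(w)\big).
$$
These vanish by the choice of $\lambda$ and by \eqref{eqn:w}. Only the terms in $t^4$ and $t^5$ remain. As $P_1\not\equiv P_2$, the curve does not lie in $X$. Hence
$$
4[P_1]+4[P_2]+[Q]=3h\equiv9[P_1],
$$
where $Q$ is the image of some $t_0\in\PP^1(\Kq)$. If $Q\equiv P_1$ or $Q\equiv P_2$, then this relation gives $P_1\equiv P_2$, a contradiction. In particular, $t_0\neq0,\infty$.

Since $u$ has non-zero weight, $|t_0|\,\|u\|\neq1$. If $|t_0|\,\|u\|<1$, then $Q=(x,y,e)$ with $|x|=1$, $|y|<1$ and $\|e\|<1$, and $e$ has type (I). The curve \eqref{eqn:plane} then reduces to $xy(x+y)=0$, and both $Q$ and $P_1$ reduce to smooth points on $y=0$. By the openness of $R$-equivalence classes \cite{KOL99}, we may move $Q$ slightly so that this plane section is smooth. Then $Q\equiv P_1$ by $(\ast)$. If $|t_0|\,\|u\|>1$, then we divide the coordinates by $y(t_0)$, and the same argument gives $Q\equiv P_2$. In either case we have a contradiction.
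\end{proof}

\subsection{Proof of Theorem \ref{thm:five}}
Let $v$ be a real place. Each component of $X(k_v)$ has an intersection number modulo $2$ with real lines, and we call it odd or even accordingly. Two odd components would meet, so there is exactly one, which we denote by $J_v$. There is at most one even component, since a line joining two of them would meet $X$ at least four times.

\begin{lemma}\label{lem:idempotent}
Let $n\geq5$, and let $P\in X(k)$ lie on $J_v$ for every real place $v$. Then the class $\rho\in X(k)/R$ of $P$ satisfies $\rho\circ\rho=\rho$.
\end{lemma}
\begin{proof}
We first show that $q_x$ is indefinite at some $x\in J_v$. A smooth real plane section has a real flex, which lies on $J_v$. The value of $q_x$ on the tangent direction of this curve changes sign at the flex. If $q_x$ were semidefinite nearby, then the locus $q_x=0$ would disconnect a neighbourhood of the flex in $J_v$. But this locus is finite, since the Gauss map is finite and has zero differential there.

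By Lemma \ref{lem:open}, the closure of $\rho$ at the real places is open and closed, so it contains $\prod_vJ_v$. We may therefore replace $P$ by a point of $\rho$ at which $q_P$ is indefinite at all real places. We may also take $q_P$ non-degenerate, as this holds on a dense open subset of $X$. By the Hasse--Minkowski theorem, the rational points of the quadric $q_P=0$ are Zariski dense.

The form $c_P$ is not divisible by $q_P$, since $X$ contains no linear space of dimension $n-1$. So there is a rational line, not contained in $X$, with triple contact at $P$. A general plane through it cuts out a smooth curve on which $P\circ P=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
(i) We have $A_0(X_v)=0$ at complex places and, by Proposition \ref{prop:local}, at finite places. At a real place, $A_0(X_v)$ is $0$ or $\Z/2\Z$ according as $X(k_v)$ is connected or not; in the second case, the class of a cycle is the parity of the number of its real points on the even component \cite{CTI}. The target of \eqref{eqn:loc} is thus $(\Z/2\Z)^r$, and the map is injective by Theorem \ref{thm:main}.

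For surjectivity, let $X(k_v)$ be disconnected. Choose $k_1/k$ of odd degree over which $X$ contains a line, a point $O\in X(k_1)$ and a real place $w$ of $k_1$ above $v$. By weak approximation \cite{HAR}, there is $P\in X(k_1)$ which lies on a different component from $O$ at $w$ and on the same component at all other real places. Then $\Tr_{k_1/k}([P]-[O])$ is non-trivial exactly at $v$.

(ii) The condition is necessary because $\PP^1(\R)$ is connected. Conversely, suppose that $O,P\in X(k)$ lie on the same component at each real place. Moving $P$ in its $R$-equivalence class, we may assume that both lie on a smooth plane section $E$, with origin $O$. By (i), we have $[P]=[O]$. Proposition \ref{prop:abel} then gives $2^jP\in N_E$ for some $j$.

Each real line meets $J_v$ an odd number of times. Hence the points $O\circ O=\theta$ and $O\circ P=\theta-P$ lie on every $J_v$. For each of these two points $x$, Lemma \ref{lem:idempotent} gives $\theta-3x\in N_E$. So $2\theta$ and $3P-2\theta$ lie in $N_E$, and therefore $3P\in N_E$. It follows that $P\in N_E$, i.e.\ $P$ is $R$-equivalent to $O$.
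\end{proof}

\end{document}
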